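\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\def\RM{\mathbb{R}}
\def\ZM{\mathbb{Z}}
\def\CM{\mathbb{C}}
\def\HM{\mathbb{H}}
\def\SM{\mathbb{S}}
\def\PM{\mathbb{P}}
\def\BM{\mathbb{B}}
\def\SO{\mathrm{SO}}
\def\SU{\mathrm{SU}}
\def\PU{\mathrm{PU}}
\def\Sp{\mathrm{Sp}}
\def\so{\mathfrak{so}}
\def\su{\mathfrak{su}}
\def\mm{\mathfrak{m}}
\def\del{\partial}
\def\dbar{\bar\partial}
\def\f{\varphi}
\def\eps{\varepsilon}
\def\Re{\mathrm{Re}\,}
\def\tD{\tilde D}

\newtheorem{epr}{Proposition}[section]
\newtheorem{ath}[epr]{Theorem}
\newtheorem{elem}[epr]{Lemma}
\theoremstyle{definition}
\newtheorem{ede}[epr]{Definition}
\newtheorem{ere}[epr]{Remark}
\newtheorem{exe}[epr]{Example}

\title{Fat bundles over simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many closed simply connected $4$-manifolds, both spin and non-spin, which carry a fat $\SO(3)$-connection. The associated fat bundles, with fibres $\SM^2$, $\SO(3)$ and $\SM^3$, have total spaces with arbitrarily large second Betti number. This solves the existence problem for non-homogeneous fat bundles with simply connected base and non-abelian structure group, in every dimension of the base in which such bundles can exist. It also answers questions of Fine and Panov on negative definite connections. The examples come from abelian covers of a complex hyperbolic orbifold, whose singularities are resolved with respect to the opposite orientation.

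\bigskip

\noindent
2020 {\it Mathematics Subject Classification}: Primary 53C05, 53C20, 53C28, 32Q45.

\medskip
\noindent{\it Keywords:} fat bundle, definite connection, ball quotient, Hirzebruch--Jung resolution, twistor space.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that fatness does not force a bundle over a simply connected manifold to be homogeneous, and does not even bound its Betti numbers.

Following Weinstein \cite{W}, one calls a Riemannian submersion with totally geodesic fibres {\em fat} when every plane spanned by a vertical and a horizontal vector has positive sectional curvature. Fat circle bundles correspond to integral symplectic forms on the base and are abundant. For larger fibres the condition is overdetermined. The dimension of the base must be divisible by $4$, and further obstructions were found by Weinstein, by Derdzi\'nski and Rigas \cite{DR}, and by Florit and Ziller \cite{FZ}.

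B\'erard-Bergery \cite{BB} determined the homogeneous fat bundles. Moroianu and Semmelmann \cite{MS} classified the bundle-like metrics with curvature constancy, which form a distinguished class of fat bundles. With fibres of dimension at least two, they found only homogeneous bundles and bundles built from positive quaternion-K\"ahler manifolds. The latter are homogeneous too, according to the recently announced proofs of the LeBrun--Salamon conjecture \cite{O,HLW}. In \cite{MS}, with reference to Ziller's notes \cite{Z}, the existence of non-homogeneous fat bundles with fibre dimension larger than one is recorded as an open question.

Two kinds of examples have to be set aside when reading this question. A $K3$ surface with two rational hyper-K\"ahler forms carries a fat $T^2$-bundle. Also, the twistor spaces of sufficiently pinched negatively curved manifolds and of some Gromov--Thurston manifolds are fat, by work of Reznikov \cite{R} and of Fine and Panov \cite{FP1}. In the first case the structure group is abelian, and in the second the base is aspherical. For a closed simply connected base and a non-abelian structure group, we know of no earlier example beyond the homogeneous bundles.

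The basic case is that of fat $\SO(3)$-connections over $4$-manifolds, called {\em definite connections} in \cite{FP1}. They are either positive, as on $\SM^4$, or negative, as on real and complex hyperbolic manifolds. Fine and Panov asked whether a closed manifold with a negative definite connection can have non-trivial higher homotopy groups, and whether its fundamental group must be infinite.

Our main result, Theorem \ref{main}, is that there are closed {\em simply connected} $4$-manifolds with negative definite connections and arbitrarily large $b_2$. They can be chosen spin or non-spin. We deduce in Theorem \ref{fat} the existence of infinitely many fat $\SM^2$-bundles, fat principal $\SO(3)$-bundles and fat principal $\SM^3$-bundles over simply connected $4$-manifolds, and of fat $\SM^3$-bundles over simply connected bases of every dimension divisible by $4$. Their total spaces are not homotopy equivalent to homogeneous spaces.

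The construction starts from Hirzebruch's complex hyperbolic orbifold structure on the del Pezzo surface of degree five \cite{H}. The definite connection of a complex hyperbolic surface induces the orientation {\em opposite} to the complex one. In Section \ref{def} we observe that it can be written in terms of a complex structure inducing this opposite orientation, a volume form and a holomorphic vector field. In Section \ref{cov} we resolve the singularities of a branched cover using such complex structures. We then extend the connection over the resolution by changing the volume form (Theorem \ref{ext}). In Section \ref{ex} we exhibit covers to which this applies and whose singular points kill the fundamental group.

Several ideas are borrowed. The smoothing of cone angles larger than $2\pi$ goes back to Gromov and Thurston \cite{GT}. Fine and Panov \cite{FP1} found definite connections on $\mathcal O(-n)\to\CM\PM^1$ for $n\ge3$, and proposed using them to resolve isolated singularities of hyperbolic orbifolds. We resolve singular points lying on the branch curves instead, where the cone angles leave enough room. The local form of our connections is close to Przanowski's description of Hermitian self-dual Einstein metrics \cite{P}. Abelian covers of the same del Pezzo surface were used for other purposes in \cite{H,BC}.

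\section{Definite connections}\label{def}

Let $P\to M$ be a principal $G$-bundle with a connection of curvature $F$, where $G$ is compact, and let $H\subset G$ be a closed subgroup. The bundle $P/H\to M$, with a connection metric, is fat if and only if $\langle F,y\rangle$ is non-degenerate on the horizontal spaces for all non-zero $y\in\mathfrak h^\perp$ (see \cite{W} or \cite[Section 1]{FZ}).

\begin{ede}
A metric connection on an oriented Euclidean bundle $E$ of rank $3$ over a $4$-manifold $M$ is {\em definite} if $\langle F,y\rangle$ is non-degenerate for all non-zero $y\in\so(E)\simeq E$.
\end{ede}

In this case the frame bundle and the unit sphere bundle of $E$ are fat. The forms $\langle F,y\rangle$ span a maximal definite sub-bundle of $\Lambda^2M$. Hence $E\simeq\Lambda^+M$ for some orientation and conformal class, and $w_2(E)=w_2(M)$. The {\em sign} of the connection records whether this isomorphism preserves the natural orientations \cite[Section 2.2]{FP1}. It is constant when $M$ is connected.

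The values of the curvature of a definite connection span $\so(E)$, so it has no non-trivial local automorphism covering the identity. Local isomorphisms between definite connections are therefore unique. We shall use two consequences without further mention. Definite connections on the sets of an open cover glue as soon as they are locally isomorphic on the overlaps. Likewise, a definite connection descends to the quotient by a free proper action of a discrete group which preserves it up to isomorphism.

\begin{ede}
A {\em model} $\mm=(J,\mu,v)$ on a $4$-manifold consists of a complex structure $J$, a volume form $\mu$ and a smooth vector field $v$ of type $(1,0)$. We identify $\mm$ with its conjugate $(-J,\mu,\bar v)$, and we allow $J$ to be defined only locally, up to sign.
\end{ede}

In holomorphic coordinates $(z,w)$ write $\mu=e^\f|dz\wedge dw|^2$ and $\lambda=v\lrcorner(dz\wedge dw)$. We associate to $\mm$ the connection on $\su(2)\simeq\RM^3$ given by
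\begin{equation}\label{A}
A(\mm)=\begin{pmatrix}\alpha&\beta\\-\bar\beta&-\alpha\end{pmatrix},\qquad
\alpha=\tfrac14(\del\f-\dbar\f),\qquad \beta=e^{\f/2}\lambda .
\end{equation}
A change of coordinates whose Jacobian has argument $\vartheta$ acts on $A(\mm)$ by the gauge transformation $\mathrm{diag}(e^{-i\vartheta/2},e^{i\vartheta/2})$. Conjugating $\mm$ replaces $A(\mm)$ by its complex conjugate, which is gauge equivalent to it. So $A(\mm)$ is a well-defined $\SO(3)$-connection.

We shall need the quantities
$$\rho=i\del\dbar\f,\qquad \delta=\del_zv^1+\del_wv^2+v(\f),\qquad N\xi=(\bar\xi v^1)\del_z+(\bar\xi v^2)\del_w,$$
where $v=v^1\del_z+v^2\del_w$ and $\xi$ is a vector of type $(1,0)$. Thus $-\rho$ is the Ricci form of $\mu$, $\delta$ is the divergence of $v$, and $N=\dbar v$. The curvature $dA+A\wedge A$ has first row $(d\alpha-\beta\wedge\bar\beta,\ d\beta+2\alpha\wedge\beta)=(i\sigma,\Theta)$, where
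\begin{equation}\label{F}
\sigma=\tfrac12\rho+i\beta\wedge\bar\beta,\qquad
\Theta=e^{\f/2}(d\lambda+\del\f\wedge\lambda)=e^{\f/2}(\delta\,dz\wedge dw+\dbar\lambda).
\end{equation}
For a real $(1,1)$-form $\sigma$ we write $\sigma[\xi]=-i\sigma(\xi,\bar\xi)$.

\begin{elem}\label{crit}
There is a universal constant $\kappa>0$ such that $A(\mm)$ is definite at every point where $\sigma>0$, $\delta\ne0$, and $\sigma[N\xi]\le\kappa^2|\delta|^2\sigma[\xi]$ for all $\xi$.
\end{elem}

\begin{proof}
Choose coordinates in which $\sigma$ is the standard K\"ahler form at the given point. The components of the curvature span the same space as $\sigma$ and the real and imaginary parts of $dz\wedge dw+\delta^{-1}\dbar\lambda$. If $N=0$, these three forms are a basis of $\Lambda^+\CM^2$. In general the coefficients of $\delta^{-1}\dbar\lambda$ are bounded by $\kappa$, and definiteness is an open condition.
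\end{proof}

\begin{exe}\label{hyp}
Let $\BM=\{(x,y)\in\CM^2\ |\ \Delta:=1-|x|^2-|y|^2>0\}$. Let $Q\to\BM$ be the bundle whose fibre is the orthogonal complement of $(1,x,y)$ in $\CM^3$ for the Hermitian form of signature $(-,+,+)$. The connection $A^h$ induced on $\su(Q)$ is invariant under $\PU(2,1)$. It is the Levi-Civita connection on the primitive $(1,1)$-forms of the complex hyperbolic plane.

Set $u=\bar y/(1-|x|^2)$ and consider the unitary frame
$$\zeta_1=\frac{(\bar x,1,0)}{\sqrt{1-|x|^2}},\qquad \zeta_2=\sqrt{\frac{1-|x|^2}{\Delta}}\;(u,xu,1).$$
Take $(u,x)$ as holomorphic coordinates. They induce the orientation opposite to that of $(x,y)$. The connection forms $\omega_{jl}=\langle d\zeta_l,\zeta_j\rangle$ are
$$\omega_{11}=-\tfrac12(\del-\dbar)\log(1-|x|^2),\quad
\omega_{22}=\tfrac12(\del-\dbar)\log\frac{\Delta}{1-|x|^2},\quad
\omega_{12}=\frac{u\,dx}{\sqrt\Delta}.$$
The trace-free part of this matrix is \eqref{A} for
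$$(z,w)=(u,x),\qquad \f=-\log\Delta,\qquad v=u\del_u.$$
Since $\Delta=(1-|x|^2)(1-|u|^2(1-|x|^2))$, we have $\rho>0$ and $\delta=1$ along $\{y=0\}$. By Lemma \ref{crit} and homogeneity, $A^h$ is definite. Its sign is negative \cite{FP1}.

The stabilizer of the complex geodesic $\{y=0\}$ acts by
$$x\mapsto\frac{ax+b}{cx+d},\qquad u\mapsto e^{i\theta}(cx+d)u,\qquad \Delta\mapsto\frac{\Delta}{|cx+d|^2},$$
with $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SU(1,1)$, so it preserves this model. Every complex geodesic $C$ thus determines a model $\mm_C$ with $A(\mm_C)\simeq A^h$.

For $C=\{x=0\}$ put $u'=x/(1-|y|^2)$. Up to conjugation, $\mm_C$ is given by $(z,w)=(\bar y,u')$, $\f=-\log\Delta$ and $v=u'\del_{u'}$. The matrix \eqref{A} is then that of $A^h$ in the frame
$$\zeta'_1=\sqrt{\frac{1-|y|^2}{\Delta}}\;(\bar u',1,y\bar u'),\qquad \zeta_2'=\frac{(\bar y,0,1)}{\sqrt{1-|y|^2}}.$$
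The frames $\zeta$ and $\zeta'$ coincide on $\{x=0\}$. They transform by the same characters under the torus $T^2$ rotating $x$ and $y$.
\end{exe}

\section{Covers of ball quotients}\label{cov}

In this section $\Gamma\subset\PU(2,1)$ is a cocompact lattice, $X=\BM/\Gamma$, and $k\ge2$ is an integer. We assume that every non-trivial stabilizer in $\Gamma$ is conjugate in $\PU(2,1)$ to the group of deck transformations of
$$(x,y)\mapsto(x,y^k)\qquad\text{or}\qquad(x,y)\mapsto(x^k,y^k).$$
Then $X$ is a smooth surface, and the branch locus $D\subset X$ is a normal crossing curve. We also assume that each component of $D$ is smooth and contains a node. We write $X^\circ=X\setminus D$, and we call the components of the preimage of $D$ in $\BM$ {\em mirrors}.

\subsection{A model along the branch locus}\label{mod}

The models of two mirrors disagree where the mirrors meet, so we first interpolate between them. At each node we order the two branches and use coordinates $(x,y)$ on $\BM$ as above. Let $r>0$ be so small that the polydiscs $\{|x|,|y|\le2r\}$ around the crossing points are disjoint and meet no third mirror.

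Fix a smooth function $\tau=\tau(|y|)\in[0,1]$, equal to $0$ for $|y|\le r/2$ and to $1$ for $|y|\ge r$. On a thin neighbourhood of $\{xy=0\}$ in the polydisc, define $J$ by the coordinates
$$W=\frac{\bar y}{1-(1-\tau)|x|^2},\qquad Z=\frac{x}{1-\tau|y|^2},$$
and set
\begin{equation}\label{v}
\mu_0=\Delta^{-1}|dW\wedge dZ|^2,\qquad v=(1-t)\,W\del_W+t\,Z\del_Z .
\end{equation}
Here $t=t(|W|)\in[0,1]$ is smooth, vanishes near $W=0$, equals $1$ for $|W|\ge r'$, where $r'\le r/4$, and satisfies $|W\del_Wt|\le\eps$. Such a function exists for all $\eps,r'>0$.

This model is $T^2$-invariant. It equals $\mm_{\{y=0\}}$ near $\{y=0\}$, and $\mm_{\{x=0\}}$ near $\{x=0,\ |y|>r\}$. Together with the models of the mirrors, it gives a $\Gamma$-invariant model $\mm_0=(J,\mu_0,v)$ near the union of the mirrors. Note that $J$ and $\mu_0$ do not depend on $t$. We denote by $\rho_0$ and $\delta_0$ the quantities $\rho$ and $\delta$ of $\mm_0$.

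\begin{epr}\label{normal}
For all sufficiently small $r$ and $\eps$, the manifold $X^\circ$ carries a definite connection which is isomorphic to $A(\mm_0)$ near $D$ and to $A^h$ outside a small neighbourhood of $D$. Moreover, near the mirrors we have
\begin{equation}\label{est0}
\rho_0>0,\qquad \Re\delta_0\ge\tfrac12,\qquad \rho_0[N\xi]\le4\eps^2\rho_0[\xi].
\end{equation}
\end{epr}

\begin{proof}
By Example \ref{hyp}, only a neighbourhood of the disc $S=\{x=0,\ |y|\le2r\}$ needs attention. There $\zeta'=\zeta\exp\Xi$, where $\Xi$ is a $T^2$-equivariant $\mathfrak u(2)$-valued function vanishing on $S$. Let $B$ be the matrix of $A^h$ in the frame $\zeta\exp(t\Xi)$. Let $A$ be the matrix \eqref{A} of $\mm_0$ in the coordinates $(W,Z)$, for which $\lambda=(1-t)W\,dZ-tZ\,dW$. The form $\eta=A-B$ vanishes identically near $y=0$ and for $|y|>r$.

We claim that $\eta$ vanishes at the points of $S$. At such a point $B$ is the convex combination, with weights $1-t$ and $t$, of the matrices of $A^h$ in the frames $\zeta$ and $\zeta'$. These two matrices and $A$ all have the first diagonal entry $-\frac14(\del-\dbar)\log(1-|W|^2)$. Their upper right entries are respectively
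$$\frac{\bar y\,dx}{\sqrt\Delta},\qquad 0,\qquad \frac{(1-t)\,\bar y\,dx}{(1-\tau|y|^2)\sqrt\Delta}.$$
The claim follows because $(1-t)\tau=0$ on $S$. Hence $|\eta|=O(|x|)$.

The function $\f=-\log\Delta$ depends only on $|Z|^2$ and $|W|^2$, and
$$\f=-\log(1-|W|^2)+(1+O(r^2))|Z|^2+O(|Z|^4).$$
At the points of $S$ we therefore get
\begin{align*}
\rho_0&=(1+O(r^2))\,i\,dW\wedge d\bar W+(1+O(r^2))\,i\,dZ\wedge d\bar Z,\\
\delta_0&=1+(1-t)W\del_W\f-W\del_Wt,\\
N\xi&=-(\bar\xi t)\,W\del_W .
\end{align*}
This gives \eqref{est0}. Let $F_0$ be the curvature of $A^h$ at the origin in the frame $\zeta$. By \eqref{F}, the curvature $F_A$ equals $F_0+O(r+\eps)$ along $S$. Since $\Xi=0$ on $S$, we also have $F_B=F_0+O(r)$ there. The constants in these two estimates are universal. So for small $r$ and $\eps$, all convex combinations of $F_A$ and $F_B$ along $S$ are definite.

Now take a cut-off function $\gamma(|x|)\in[0,1]$ equal to $1$ near $x=0$. The curvature of $B+\gamma\eta$ is
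$$(1-\gamma)F_B+\gamma F_A+d\gamma\wedge\eta+(\gamma^2-\gamma)\eta\wedge\eta .$$
Using a cut-off in the variable $\log|x|$, we can make both the support of $\gamma$ and $\sup|x||d\gamma|$ as small as we wish. The last two terms are then small, and $B+\gamma\eta$ is definite. It is $T^2$-equivariant, equals $A$ near $S$, and equals $B$ near the boundary of the region considered. We make this modification $\Gamma$-equivariantly at all crossing points and pass to the quotient.
\end{proof}

From now on $r$ is fixed, and $t$ remains at our disposal.

\subsection{The opposite resolution}\label{res}

The structure $J$ descends to a neighbourhood of $D$ in the topological manifold $X$. Local holomorphic coordinates are $(Z^k,W^k)$ near the nodes and $(x,u^k)$ elsewhere. It induces the orientation opposite to that of $X$, and its sign can be fixed along any single component of $D$.

Let $M^\circ\to X^\circ$ be a finite connected Galois covering. Near $D$ we complete it to a normal branched covering, holomorphic for $J$. Its singular points are cyclic quotient singularities lying over the nodes.

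\begin{ede}
The {\em opposite resolution} of $M^\circ$ is the closed $4$-manifold $M$ obtained by resolving these singularities minimally with respect to $J$. We orient it by $J$ and put $\tD=M\setminus M^\circ$.
\end{ede}

We recall the toric description of this resolution (\cite[Section 2.6]{Fu}, \cite[III.5]{BHPV}). At a node let $m$ and $m'$ be the commuting meridians of the branches $\{x=0\}$ and $\{y=0\}$, oriented by the {\em original} complex structure of $X$. The loop with winding numbers $(i,j)$ in the coordinates $(Z^k,W^k)$ is $m^im'^{-j}$. Set
$$\Lambda=\{(i,j)\in\ZM^2\ |\ m^im'^{-j}\in\pi_1(M^\circ)\}.$$
Consider the convex hull of the non-zero points of $\Lambda$ in the closed positive quadrant. Let $e_0,\dots,e_{s+1}$ be the successive points of $\Lambda$ on its compact edges, starting on the first axis. We call them the {\em rays} of the node. Two consecutive rays form a basis of $\Lambda$, and
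$$e_{a-1}+e_{a+1}=b_ae_a\qquad(1\le a\le s)$$
for some integers $b_a\ge2$. Consecutive rays $e=(i,j)$ and $e'=(i',j')$ define a chart $(z,w)$ of $M$ in which
\begin{equation}\label{chart}
Z^k=z^iw^{i'},\qquad W^k=z^jw^{j'}.
\end{equation}
The curve $\{z=0\}$ corresponds to $e$ and has meridian $m^im'^{-j}$. The rays $e_1,\dots,e_s$ give a chain of {\em exceptional} spheres with self-intersections $-b_a$. The rays $e_0$ and $e_{s+1}$ give components of $\tD$ which cover components of $D$. We call these {\em long}. Reordering the two branches merely exchanges $i$ and $j$.

\subsection{Extending the connection}

\begin{ath}\label{ext}
The opposite resolution $M$ carries a negative definite connection if the following two conditions hold:
\begin{itemize}
\item[(a)] every ray $(i,j)$ of every node satisfies $i+j>k$;
\item[(b)] every component $C$ of $\tD$ satisfies $\chi(C)+C\cdot C<0$.
\end{itemize}
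\end{ath}

\begin{proof}
We pull back the connection of Proposition \ref{normal} to $M^\circ$. Near $\tD$ it comes from the model $(J,\mu_0,v)$. The structure $J$ extends over $\tD$, and so does $v$. Indeed, in the chart \eqref{chart} we have, for all real $c_1,c_2$,
\begin{equation}\label{weights}
c_1Z\del_Z+c_2W\del_W=p\,z\del_z+p'w\del_w,\qquad\text{where } pe+p'e'=k(c_1,c_2).
\end{equation}
Moreover, $t$ vanishes near the exceptional curves and is a function of $|w|$ in the chart of $(e_0,e_1)$. Away from the nodes, $v=u\del_u$ is a constant multiple of $z\del_z$, where $z$ is a root of $u^k$. Only $\mu_0$ degenerates along $\tD$, and we shall replace it.

\smallskip
{\bf Step 1. A smooth volume form.} By (b) and the adjunction formula, the canonical bundle of $J$ has positive degree on each component of $\tD$. Lemma \ref{app} provides a smooth volume form $\mu_1$ near $\tD$ with $\rho_1>0$, whose restriction to each exceptional curve is rotation invariant. It does not depend on $t$. We write $\f_1$ for its local weights and $\delta_1$ for the divergence of $v$ with respect to $\mu_1$.

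\smallskip
{\bf Step 2. The choice of $t$.} For consecutive rays $e,e'$, let $\ell$ be the linear form with $\ell(e)=\ell(e')=1$. By convexity, $\ell\ge1$ on all non-zero points of $\Lambda$ in the quadrant. Hence $\ell(1,0)$ and $\ell(0,1)$ are positive. Choose $c\in(0,\frac12]$ such that all the numbers $k\ell(1,0)$ and $k\ell(0,1)$ are at least $2c$. In \eqref{weights} we have $p+p'=k\ell(c_1,c_2)$. We estimate $\delta_1$ on $\tD$ in three cases.

\noindent$\bullet$ Consider a long curve, of ramification index $n$, at a point where $v=\frac kn z\del_z$. Then $\delta_1=k/n\ge2c$, since $(n,0)$ or $(0,n)$ is a ray.

\noindent$\bullet$ On an exceptional curve $\{z=0\}$ we have $v=W\del_W$ and $\delta_1=p+p'+p'w\del_w\f_1$. This function is real and monotone in $|w|$, because $\f_1$ is rotation invariant and subharmonic on the curve. It lies between its values at the two nodes of the curve, so $\delta_1\ge2c$.

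\noindent$\bullet$ It remains to consider the discs $\{z=0,\ |W|\le r'\}$ in the charts of $(e_0,e_1)$. There $W^k=w^{j'}$ and $p'=k(1-t)/j'$, so
$$\delta_1=k\ell(t,1-t)+p'w\del_w\f_1-W\del_Wt .$$
The first term is at least $2c$. The other two are as small as we wish when $r'$ and $\eps$ are small.

\smallskip
Next, $N\xi=(\bar\xi t)\,T$, where $T=Z\del_Z-W\del_W$. On the discs just considered, $N\xi$ is a multiple of $\del_w$ whose coefficient has modulus at most $\eps|dw(\xi)|$. Thus $\rho_1[N\xi]\le C\eps^2\rho_1[\xi]$ there, with $C$ independent of $t$.

Combining this with \eqref{est0}, we can fix $t$ and a compact neighbourhood $U$ of $\tD$ with the following properties. The connection on $U\setminus\tD$ is $A(J,\mu_0,v)$, and
\begin{equation}\label{est}
\rho_\iota>0,\qquad\Re\delta_\iota\ge c,\qquad \rho_\iota[N\xi]\le\tfrac14\kappa^2c^2\rho_\iota[\xi]
\end{equation}
holds on $U\setminus\tD$ for $\iota=0$ and on $U$ for $\iota=1$.

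\smallskip
{\bf Step 3. Interpolation.} In the chart \eqref{chart}, $\mu_0$ is a constant multiple of
$$\Delta^{-1}|z|^{2(i+j)/k-2}\,|w|^{2(i'+j')/k-2}\,|dz\wedge dw|^2 .$$
The same formula without the factor in $w$ describes its order of vanishing along the long curves. By (a), the function $f=\log(\mu_0/\mu_1)$ tends to $-\infty$ along $\tD$. On the support of $dt$ in $U$, the function $Tf$ is bounded, and
\begin{equation}\label{dt}
|\bar\xi t|^2\le C\rho_\iota[\xi]\qquad(\iota=0,1).
\end{equation}
The last estimate holds because $t$ is smooth both on $\BM$ and on $M$.

Let $R$ be so large that $U_R=\tD\cup\{f\le-R\}$ lies in the interior of $U$. Choose a smooth convex function $h$ on $\RM$ which is the identity on $[-R,\infty)$, is constant near $-\infty$, and satisfies $h''\le e^{-R}$. Set
$$\mu=e^{h(f)}\mu_1.$$
This is a smooth volume form on $U$. It equals $\mu_0$ outside $U_R$ and is a constant multiple of $\mu_1$ near $\tD$.

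Put $\theta=h'(f)\in[0,1]$ and $\hat\rho=\theta\rho_0+(1-\theta)\rho_1$. For the model $(J,\mu,v)$ we have
$$\delta=\theta\delta_0+(1-\theta)\delta_1,\qquad
\sigma=\tfrac12\hat\rho+\tfrac12h''(f)\,i\del f\wedge\dbar f+i\beta\wedge\bar\beta .$$
Hence $|\delta|\ge c$ and $\sigma\ge\frac12\hat\rho>0$. On $U_R$ we have $\mu\le e^{-R}\mu_1$, so $|\beta(T)|^2=O(e^{-R})$ on the support of $dt$. Using \eqref{est} and \eqref{dt}, we obtain on $U_R$
\begin{align*}
\sigma[N\xi]&=\tfrac12\hat\rho[N\xi]+|\bar\xi t|^2\left(\tfrac12h''(f)|Tf|^2+|\beta(T)|^2\right)\\
&\le\left(\tfrac14\kappa^2c^2+C'e^{-R}\right)\sigma[\xi],
\end{align*}
with $C'$ independent of $R$. For large $R$, Lemma \ref{crit} shows that $A(J,\mu,v)$ is definite on $U_R$. It agrees with the given connection on $U\setminus U_R$, so we have a definite connection on $M$. Its sign is negative, since it is isomorphic to $A^h$ on an open set.
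\end{proof}

\section{Non-homogeneous fat bundles}\label{ex}

\subsection{Abelian covers of the quintic del Pezzo surface}

Let $X=\overline{\mathcal M}_{0,5}$ be the blow-up of $\CM\PM^2$ at four points in general position. Its ten lines $D_{ij}$, $1\le i<j\le5$, are spheres of self-intersection $-1$. Two of them meet exactly when their index pairs are disjoint. Their union $D$ thus has fifteen nodes, three on each line.

Hirzebruch \cite{H} showed that the $(\ZM/5)^5$-cover of $X$ branched to order $5$ along $D$ is a smooth compact quotient of $\BM$ (see also \cite{DM}). Let $\Gamma$ consist of all lifts of its deck transformations to $\BM$. The stabilizers in $\Gamma$ are generated by one reflection, or two commuting reflections, of order $5$. So the assumptions of Section \ref{cov} hold with $k=5$.

The group $G=\pi_1(X^\circ)$ is the pure mapping class group of a sphere with five punctures, that is, the pure braid group on four strands modulo its centre. Meridians are Dehn twists, and the two meridians at a node are the twists about two disjoint curves (see \cite{FM} for background).

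Place the punctures in cyclic order on the equator. Let $g_{12},g_{23},g_{34},g_{45},g_{15}$ be the twists around the five equatorial arcs. These elements generate $G$. Indeed, in terms of the standard generators $A_{ij}$ of the pure braid group, they are
$$A_{12},\quad A_{23},\quad A_{34},\quad A_{12}A_{13}A_{23},\quad A_{23}A_{24}A_{34},$$
and the centre is generated by $A_{12}A_{13}A_{23}A_{14}A_{24}A_{34}$. Two of the five twists commute when their indices are disjoint, and they are then the meridians at the corresponding node.

Let $m_{ij}\in H_1(X^\circ)$ be the class of the meridian of $D_{ij}$. The classes $m_{12},m_{23},m_{34},m_{45},m_{15}$ form a basis, and the lantern relation gives
\begin{equation}\label{lantern}
m_{ij}+m_{jl}+m_{il}=m_{ab}\qquad\text{for }\{i,j,l,a,b\}=\{1,\dots,5\}.
\end{equation}

We write $[b_1,\dots,b_s]=b_1-1/(b_2-\cdots-1/b_s)$.

\begin{ede}
A triple $(n,q,q')$ of positive integers, with $q$ and $q'$ prime to $n$, is {\em admissible} if the following conditions hold:
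\begin{itemize}
\item $n/q=[b_1,\dots,b_s]$ and $n/q'=[b'_1,\dots,b'_{s'}]$, where $s,s'\ge3$ and all entries are at least $4$;
\item $d:=\gcd(n,q-1,q'-1)$ satisfies $3\le d\le n/3$.
\end{itemize}
\end{ede}

An admissible triple defines a surjection $\Phi:G\to(\ZM/n)^3$ by the left half of Table 1. The right half follows from \eqref{lantern}.

\medskip
\begin{center}
\begin{tabular}{|c|c||c|c|}\hline
meridian & image & meridian & image\\ \hline\hline
$m_{12}$ & $(1,0,0)$ & $m_{13}$ & $(-1,-1,1)$\\ \hline
$m_{34}$ & $(q,0,0)$ & $m_{24}$ & $(-q,q'-1,0)$\\ \hline
$m_{23}$ & $(0,1,0)$ & $m_{25}$ & $(q-1,-q',0)$\\ \hline
$m_{15}$ & $(0,q',0)$ & $m_{14}$ & $(0,1-q',-1)$\\ \hline
$m_{45}$ & $(0,0,1)$ & $m_{35}$ & $(1-q,0,-1)$\\ \hline
\end{tabular}

\smallskip
Table 1. The homomorphism $\Phi$
\end{center}
\medskip

Let $M^\circ$ be the covering with $\pi_1(M^\circ)=\ker\Phi$, and let $M=M(n,q,q')$ be its opposite resolution. All ten meridians have order $n$ in $(\ZM/n)^3$. The nodes are of three types.

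\noindent$\bullet$ {\em Type I.} These are the twelve nodes other than $D_{12}\cap D_{34}$, $D_{23}\cap D_{15}$ and $D_{14}\cap D_{35}$. For each of them, the two vectors in Table 1 have a $2\times2$ minor equal, up to sign, to $1$, $q$, $q'$ or $qq'$. Hence $\Lambda=n\ZM^2$, and the rays are $(n,0)$ and $(0,n)$.

\noindent$\bullet$ {\em Type II.} At $D_{12}\cap D_{34}$ we have $\Lambda=\{(i,j)\ |\ i\equiv qj \bmod n\}$. The rays are
$$e_0=(n,0),\quad e_1=(q,1),\quad\dots,\quad e_s=(1,q^*),\quad e_{s+1}=(0,n),$$
where $qq^*\equiv1 \bmod n$. The exceptional curves have self-intersections $-b_1,\dots,-b_s$. The node $D_{23}\cap D_{15}$ is similar, with $q'$ in place of $q$.

\noindent$\bullet$ {\em Type III.} At $D_{14}\cap D_{35}$ the equation $i\Phi(m_{14})=j\Phi(m_{35})$ says that $i\equiv j\bmod n$ and that $n/d$ divides $i$. The rays are $(n,0)$, $(n/d,n/d)$ and $(0,n)$. The exceptional curve has self-intersection $-d$.

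\begin{epr}\label{conn}
For every admissible triple, $M(n,q,q')$ carries a negative definite connection.
\end{epr}

\begin{proof}
We check the hypotheses of Theorem \ref{ext}. At a node of type II, the second coordinates of $e_0,e_1,\dots$ increase, starting with $0,1,b_1\ge4$ and $b_1b_2-1\ge15$. The first coordinates behave in the same way from the other end. As $s\ge3$, we get $n>q,q^*\ge15$, and $i+j\ge8$ for all rays. At the node of type III we have $2n/d\ge6$. This proves (a).

Condition (b) holds for the exceptional spheres, whose self-intersections are at most $-3$. Let $C$ be a long curve covering a line $L$ with degree $\nu$. At each of the three nodes $o\in L$, take $L$ as the first branch and write $e_1=(i_o,j_o)$. By \eqref{chart}, $C$ has $\nu/j_o$ points over $o$. Thus
$$\chi(C)=\nu\Big(-1+\sum_o\frac1{j_o}\Big).$$
For the orientation given by $J$ we have $L\cdot L=+1$. The pull-back of $L$ contains $C$ with multiplicity $n$, and contains the curves of the ray $e_1$ with multiplicity $i_o$. The projection formula gives $n\,C\cdot C+\sum_o\nu i_o/j_o=\nu$. Therefore
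$$\frac n\nu\big(\chi(C)+C\cdot C\big)=1-n+\sum_o\frac{n-i_o}{j_o}.$$
A node of type I contributes $1$ to the sum. A node of type II contributes $n-i_o$, with $i_o\ge15$. The node of type III contributes $d-1$. Each line contains at least two nodes of type I. The right-hand side is thus $4-n$, $3-i_o$ or $d+2-n$, and is negative in all cases.
\end{proof}

\subsection{Topology}

\begin{epr}\label{pi}
The manifold $M=M(n,q,q')$ is simply connected, and $b_2(M)>n^3$.
\end{epr}

\begin{proof}
The group $\pi_1(M)$ is the quotient of $\ker\Phi$ by the meridians of all components of $\tD$. The covering is Galois and the rays generate $\Lambda$. So $\pi_1(M)=\ker\Phi/G_0$, where $G_0$ is the normal subgroup of $G$ generated by the elements $m^im'^{-j}$, $(i,j)\in\Lambda$, of all the nodes. In $G/G_0$ we have
$$g_{12}^n=g_{23}^n=g_{45}^n=1,\qquad g_{34}=g_{12}^q,\qquad g_{15}=g_{23}^{q'} .$$
This group is therefore generated by $g_{12}$, $g_{23}$ and $g_{45}$. The element $g_{45}$ commutes with the other two. Since $g_{34}$ commutes with $g_{15}$, and $q,q'$ are prime to $n$, the elements $g_{12}$ and $g_{23}$ commute as well. Hence $G/G_0$ has order at most $n^3$. It surjects onto $(\ZM/n)^3$, so $G_0=\ker\Phi$.

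We have $\chi(X^\circ)=2$. Each line, with its nodes removed, has Euler characteristic $-1$ and is covered with degree $n^2$. Over a node of type I, II or III there lie respectively $n$ points, $n^2$ chains or $nd$ spheres. Consequently
$$b_2(M)+2=2n^3-10n^2+12n+(s+s'+2)n^2+2nd>n^3+2. \qedhere$$
\end{proof}

\begin{elem}\label{spin}
If $n$ and all the entries $b_a,b'_a$ are even, and $(q+q'-2)/d$ is odd, then $M(n,q,q')$ is spin.
\end{elem}

\begin{proof}
A spin structure on $M^\circ$ extends to $M$ if it extends over a small disc transverse to each component of $\tD$. The nodes of $\tD$ cause no obstruction, as their links are $3$-spheres.

The pentagon $D_{12}+D_{34}+D_{15}+D_{23}+D_{45}$ is an anticanonical divisor of $X$. Let $\Omega$ be a meromorphic $2$-form with simple poles along it and no other zeros or poles. It defines a spin structure on $X^\circ$, and hence on $M^\circ$, for either orientation.

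Near a node, in the original coordinates $(x_1,x_2)=(x^5,y^5)$, the form $\Omega$ is a unit times
$$x_1^{\epsilon_1}x_2^{\epsilon_2}\,d\log x_1\wedge d\log x_2 .$$
The exponent is $0$ for a line of the pentagon and $1$ for the other lines. On the meridian of a ray $(i,j)$, the spin structure of $\Omega$ thus differs from that of the torus invariant framing by $\epsilon_1i+\epsilon_2j$ modulo $2$. This number is even for all rays: $n$ is even, the nodes of type II are vertices of the pentagon, and $\epsilon_1=\epsilon_2=1$ at the node of type III.

In a chart \eqref{chart}, the invariant framing is homotopic, up to a constant linear map, to $(z\del_z,w\del_w)$. Its spin structure does not extend over a transverse disc. So the spin structure of $\Omega$ extends across no component of $\tD$. It is enough to twist it by a homomorphism $\psi:\ker\Phi\to\ZM/2$ which equals $1$ on all meridians of $\tD$.

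The image of $\ker\Phi$ in $H_1(X^\circ)$ is free, with basis
$$nm_{12},\quad nm_{23},\quad nm_{45},\quad r_1=qm_{12}-m_{34},\quad r_2=q'm_{23}-m_{15}.$$
Define $\psi$ to be $1$ on each of these five elements. At a node of type II it equals $1$ on the rays $e_0$ and $e_1$. It then equals $1$ on all rays, by the recursion $e_{a+1}=b_ae_a-e_{a-1}$ with $b_a$ even. In particular $\psi(nm_{ij})=1$ for the five lines of the pentagon. By \eqref{lantern}, the same holds for the other five lines. Finally,
$$\frac nd(m_{14}-m_{35})=\frac{q-1}d\,nm_{12}-\frac{q'-1}d\,nm_{23}+\frac nd(r_2-r_1),$$
and $\psi$ takes the value $(q+q'-2)/d\equiv1$ on this class.
\end{proof}

\subsection{The examples}

Table 2 lists two infinite families of admissible triples. They are checked using the identities
$$[4,b,4]=\frac{16b-8}{4b-1},\qquad [4,4,b,4,4]=\frac{225b-120}{60b-31}.$$

\medskip
\begin{center}
\begin{tabular}{|c|c|c|}\hline
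 & $b\ge5$ odd & $j\ge0$\\ \hline\hline
$d$ & $4b-2$ & $58+120j$\\ \hline
$(n,q,q')$ & $(4d,\ d+1,\ d+1)$ & $(60d,\ 15d+1,\ 16d+1)$\\ \hline
$n/q$ & $[4,b,4]$ & $[4,\ 218+450j,\ 4]$\\ \hline
$n/q'$ & $[4,b,4]$ & $[4,4,\ 16+32j,\ 4,4]$\\ \hline
\end{tabular}

\smallskip
Table 2. Two families of admissible triples
\end{center}
\medskip

The manifolds of the first family contain spheres of odd self-intersection $-b$, so they are not spin. In the second family $(q+q'-2)/d=31$, so these manifolds are spin by Lemma \ref{spin}. Propositions \ref{conn} and \ref{pi} now give our main result.

\begin{ath}\label{main}
There exist closed simply connected $4$-manifolds with arbitrarily large second Betti number which carry a negative definite connection. They can be chosen to be spin, and they can be chosen to be non-spin.
\end{ath}

\begin{ath}\label{fat}
For each row of Table $3$, and each $m\ge1$ in the last row, there are infinitely many fat bundles with the indicated fibre and structure group such that:
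\begin{itemize}
\item[(i)] the base and the total space are closed and simply connected;
\item[(ii)] the total spaces have pairwise distinct second Betti numbers;
\item[(iii)] no total space is homotopy equivalent to a compact homogeneous space or biquotient, and none admits a metric of non-negative sectional curvature.
\end{itemize}
\end{ath}

\medskip
\begin{center}
\begin{tabular}{|c|l|l|c|}\hline
Fibre & Structure group & Base & Dimension of the base\\ \hline\hline
$\SM^2$ & $\SO(3)$ & $M$ & $4$\\ \hline
$\SO(3)$ & $\SO(3)$, principal & $M$ non-spin & $4$\\ \hline
$\SM^3$ & $\Sp(1)$, principal & $M$ spin & $4$\\ \hline
$\SM^3$ & $\SO(4)$ & $M\times\HM\PM^m$, $M$ spin & $4m+4$\\ \hline
\end{tabular}

\smallskip
Table 3. Non-homogeneous fat bundles, with $M$ as in Theorem \ref{main}
\end{center}
\medskip

\begin{proof}
Let $E\to M$ carry a definite connection. The first two rows are the sphere bundle and the frame bundle of $E$. The frame bundle is simply connected when $w_2(E)=w_2(M)\ne0$. When $M$ is spin, it lifts to a fat principal $\Sp(1)$-bundle $P$, which gives the third row.

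For the last row we imitate the quaternion-Sasakian bundles of \cite{MS}. Divide $P\times\SM^{4m+3}$ by the diagonal subgroup $H$ of $\Sp(1)\times\Sp(1)$. The elements of $\mathfrak h^\perp$ are the pairs $(y,-y)$. For $y\ne0$ the corresponding curvature form is the direct sum of non-degenerate forms on the two factors of the base, because the Hopf bundle is fat. So this $\SM^3$-bundle is fat.

In all cases the total space is simply connected, and its second Betti number is at least $b_2(M)$. A simply connected compact homogeneous space or biquotient is rationally elliptic, so its second Betti number is at most half its dimension \cite[Section 32]{FHT}. By Gromov's theorem \cite{G}, the Betti numbers of a closed manifold of non-negative sectional curvature are bounded in terms of its dimension. It remains to take a sequence of manifolds $M$ with $b_2(M)$ large and increasing.
\end{proof}

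\begin{ere}
By \cite[Section 2]{FP1}, the total spaces in the first row are symplectic $6$-manifolds with $c_1=0$ and no compatible K\"ahler structure. Simply connected manifolds with these properties were constructed in \cite{FP2} by resolving orbifold twistor spaces. Ours are smooth twistor fibrations, with symplectic fibres.
\end{ere}

The following questions are left open by our construction.
\begin{itemize}
\item Our connections are negative. Whether $\SM^4$ and $\overline{\CM\PM}^2$ are the only closed manifolds with a positive definite connection, as asked in \cite{FP1}, is not addressed here. It is true in the presence of a circle symmetry \cite{FP3}.
\item Is every finitely presented group the fundamental group of a closed $4$-manifold with a definite connection?
\item The classification in \cite{MS} contains sphere bundles with fibres of dimension up to $15$. Are there non-homogeneous fat $\SM^k$-bundles with $k\ge4$ over closed simply connected manifolds?
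\end{itemize}

\section{Appendix. Volume forms near a canonically positive curve}

The following variant of a standard fact was used in Step 1 of the proof of Theorem \ref{ext}. There $S=\tD$, and $S'$ is the union of the exceptional curves, each with a rotation invariant metric. A volume form $e^\f|dz\wedge dw|^2$ is viewed as a Hermitian metric on $K^{-1}$, with local weight $\f$.

\begin{elem}\label{app}
Let $S$ be a compact normal crossing curve in a complex surface, whose components $C$ are smooth and satisfy $K\cdot C>0$. Let $S'\subset S$ be a disjoint union of chains. On each component of $S'$, let a metric on $K^{-1}$ with strictly subharmonic weights be given. Then there is a volume form near $S$ with $\rho>0$, which restricts to a constant multiple of the given metric on each component of $S'$. The same holds if the complex structure is defined only up to sign, provided that the sign can be fixed along each component.
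\end{elem}

\begin{proof}
Rescale the given metrics so that they agree at the nodes of each chain. On any other component $C$, the condition $K\cdot C>0$ gives a metric with strictly subharmonic weights $\f$.

We claim that the values of this metric at the nodes of $C$ can be prescribed. Let $w$ be a coordinate centred at a node, and let $\gamma$ be a cut-off function equal to $1$ near it. For small $\eps>0$, the weight $\f+\eps\gamma\log|w|^2$ is strictly subharmonic off the node. Near the node, replace it by its regularized maximum \cite[I.5.18]{De} with $\f-R$, where $R$ is large. The result is smooth and strictly subharmonic, and its value at the node has dropped by exactly $R$. We can do this with arbitrary large constants $R$ at the different nodes and then add one constant on $C$. This proves the claim.

We may thus assume that the metrics agree at all nodes. Extend them to a smooth volume form near $S$, using the weight $\f(z,0)+\f(0,w)-\f(0,0)$ near each node $\{zw=0\}$. Then $\rho$ is positive at the nodes and on the tangent spaces of the components.

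Let $\varrho$ be a smooth function which is locally a positive multiple of $|g|^2$, where $g$ is a reduced equation of $S$. Along $S$, the form $i\del\dbar\varrho$ is a positive multiple of $i\,dg\wedge d\bar g$. It is semi-positive, and it is positive in the directions transverse to $S$ away from the nodes. Multiplying the volume form by $e^{R'\varrho}$ with $R'$ large therefore makes $\rho$ positive along $S$, and hence near $S$, without changing the volume form on $S$. All the objects used are real, and the construction is unaffected by a change of sign of the complex structure.
\end{proof}

\end{document}
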